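\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}

\title{Towards Schrijver's rainbow path problem via influences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schrijver asked whether every $d$-regular graph with a proper edge colouring in $d$ colours has a rainbow path of length $d-1$. The directed version of his question contains Graham's rearrangement conjecture, and in both versions the best general bound has been $d-o(d)$. For large $d$, we prove the exact bound $d-1$ in all graphs and digraphs in which no $d$ vertices span an almost complete subgraph. Without this assumption we obtain $d-O(\sqrt{d\log d})$.

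Our method does not need regularity. It finds a rainbow path of length $d-O(\sqrt d\log d)$ in every properly edge-coloured graph of average degree $d$, which determines the rainbow Tur\'an number of long paths asymptotically. In contrast, we show that minimum out-degree $d$ does not force a rainbow path of length $0.998d$, answering a question of Buci\'c, Frederickson, M\"uyesser, Pokrovskiy and Yepremyan in the negative.
\end{abstract}

\section{Introduction}

This paper concerns the following question, asked for graphs by Schrijver~\cite{Sch} and for digraphs by Buci\'c, Frederickson, M\"uyesser, Pokrovskiy and Yepremyan~\cite[Problem 1.6]{BFMPY}.

\begin{problem}\label{prob:main}
Does every $d$-regular digraph with a proper edge colouring in $d$ colours have a rainbow path of length $d-1$?
\end{problem}

A digraph is \emph{$d$-regular} if all its in-degrees and out-degrees equal $d$. A colouring is \emph{proper} if the edges leaving any vertex have distinct colours, as do the edges entering it, and a path is \emph{rainbow} if it repeats no colour. Paths are directed, and their length is their number of edges. We regard a graph as a digraph by replacing each edge with two opposite edges of the same colour.

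For Cayley graphs, Problem~\ref{prob:main} asks whether a set of non-identity group elements can be ordered so that its partial products are distinct. In $\mathbb Z_p$ this is Graham's conjecture~\cite{Gra}, whose proof for large primes was completed by Pham and Sauermann~\cite{PS}, following~\cite{BK,BBKMM}. Large subsets of finite Abelian groups were then handled by Kuang and Wang~\cite{KW1} and by Nguyen, Tran and Vu~\cite{NTV}, and large subsets of all finite groups by Kuang and Wang~\cite{KW2}. The answer is also positive for large complete graphs and digraphs, by the work of Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP} on Andersen's conjecture.

Much less is known for other host graphs. Schrijver settled the undirected case for $d\le10$, and Babu, Chandran and Rajendraprasad~\cite{BCR} obtained length $d-2$ in graphs of girth $\Omega(\log d)$. The main graph-theoretic result of~\cite{BFMPY} gives length $d-o(d)$ in every properly edge-coloured $d$-regular graph, and Wilson~\cite{Wil} extended it to digraphs.

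Following~\cite{BFMPY}, call a digraph \emph{$(\alpha,d)$-locally sparse} if no set of at most $d$ vertices spans more than $\alpha d^2$ edges. Every digraph is $(1,d)$-locally sparse. Our first result solves Problem~\ref{prob:main} for large $d$ whenever this trivial bound can be improved by any fixed amount.

\begin{theorem}\label{thm:exact}
For every $\eta\in(0,1)$ there is $d_0$ such that the following holds for $d\ge d_0$. Every $(1-\eta,d)$-locally sparse $d$-regular digraph with a proper edge colouring in $d$ colours has a rainbow path of length $d-1$.
\end{theorem}

This covers all oriented graphs and, by Tur\'an's theorem, all $K_t$-free graphs for fixed $t$. The length is best possible. Indeed, take the Cayley graph of $\mathbb F_2^{d-1}$ generated by a basis and the sum of that basis. It is triangle-free for $d\ge4$, and every rainbow walk of length $d$ in it is closed. For arbitrary regular digraphs, with any number of colours, we improve the error term of~\cite{BFMPY,Wil} to nearly a square root.

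\begin{theorem}\label{thm:regular}
For $d\ge2$, every properly edge-coloured $d$-regular digraph has a rainbow path of length $d-O(\sqrt{d\log d})$.
\end{theorem}

If regularity is replaced by an assumption on the average degree, we arrive at the rainbow Tur\'an problem for paths, introduced by Keevash, Mubayi, Sudakov and Verstra\"ete~\cite{KMSV}. Here the best bound has been $7d/18-O(1)$, due to Ergemlidze, Gy\H ori and Methuku~\cite{EGM}. We obtain the optimal constant.

\begin{theorem}\label{thm:average}
Every properly edge-coloured graph of average degree $d\ge2$ has a rainbow path of length $d-O(\sqrt d\log d)$.
\end{theorem}

Thus a properly edge-coloured $n$-vertex graph with no rainbow path of length $k$ has at most $(k/2+O(\sqrt k\log k))n$ edges, while disjoint copies of $K_k$ have $(k-1)n/2$ edges. The error term is the one that Balogh and Molla~\cite{BM} obtained for complete graphs.

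We deduce Theorem~\ref{thm:average} from a result about \emph{Eulerian} digraphs, in which each vertex has equal in-degree and out-degree. It answers Problem~8.4 of~\cite{BFMPY} up to a constant factor, and asymptotically if the minimum degree tends to infinity, however slowly.

\begin{theorem}\label{thm:euler}
Let $G$ be a properly edge-coloured Eulerian digraph of average out-degree $d$.
\begin{enumerate}
\item[(a)] $G$ has a rainbow path of length at least $2d/5$.
\item[(b)] If all out-degrees are at least $\delta\ge2$, then $G$ has a rainbow path of length $\big(1-O(\delta^{-1/2}\log\delta)\big)d$.
\end{enumerate}
\end{theorem}

Problem~8.3 of~\cite{BFMPY} asks whether minimum out-degree $d$ alone forces a rainbow path of length $d-o(d)$. For graphs it does, by Theorem~\ref{thm:average}. For digraphs it does not.

\begin{theorem}\label{thm:counter}
For every sufficiently large $d$, there is a properly edge-coloured digraph of minimum out-degree at least $d$ in which every rainbow path has length less than $0.998d$.
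\end{theorem}

All our lower bounds come from one differential inequality. Keep each vertex and each colour independently at random, and consider the expected length of the longest surviving rainbow path from a random starting vertex. We show that this quantity grows at rate about $d$ as the densities increase. The only combinatorial input is that an edge can be added to the front of a path.

If colours are ignored, the inequality has no error term and gives a path of length at least $d$ in every Eulerian digraph. This is a special case of a theorem of Mubayi and Verstra\"ete~\cite{MV}, which builds on the recent proof of the Erd\H os--S\'os conjecture by averaging over vertex orderings (see~\cite{RS,Fre}). Our starting point can be viewed as a product-measure form of that idea, and it is also related to the theorem of Graham and Kleitman~\cite{GK} on increasing trails. When vertices and colours are both present, their interaction produces quadratic terms that could be as large as the main term. The key new step, Lemma~\ref{lem:quadratic}, moves these terms to neighbouring vertices, where properness makes them nearly cancel. For Theorem~\ref{thm:exact}, local sparsity lets the vertex density grow more slowly than the colour density. The total loss then drops below two edges, and integrality finishes the proof.

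\textbf{Organisation.} Section~\ref{sec:prelim} collects notation and probabilistic tools, and Section~\ref{sec:ineq} establishes the differential inequality. We prove Theorems~\ref{thm:regular}, \ref{thm:average} and~\ref{thm:euler} in Section~\ref{sec:euler}, Theorem~\ref{thm:exact} in Section~\ref{sec:exact}, and Theorem~\ref{thm:counter} in Section~\ref{sec:counter}. Section~\ref{sec:concl} describes what remains open.

\section{Notation and preliminaries}\label{sec:prelim}

\textbf{Notation.} Digraphs are finite and have no loops or parallel edges, although opposite edges are allowed. Our digraph $G$ has vertex set $V$, colour set $C$ disjoint from $V$, $n$ vertices and $m$ edges. The colour of an edge $e$ is $c(e)$. We write $N^+(v)$ and $N^-(v)$ for the out- and in-neighbourhoods of $v$, and $e_G(U,W)$ for the number of edges from $U$ to $W$. If $G$ is Eulerian, $\deg(v)$ is the common size of $N^+(v)$ and $N^-(v)$. Logarithms are natural, and $y_+:=\max\{y,0\}$.

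Let $X:=V\cup C$. A set $R\subseteq X$ is \emph{$(p,r)$-random} if it contains each vertex with probability $p$ and each colour with probability $r$, all independently. Put $\bar p:=1-p$ and $\bar r:=1-r$. For $x\in X$ and $g\colon2^X\to\mathbb R$, let
\[
\pi_x:=\Prob(x\in R),\qquad \xi_x:=\one[x\in R]-\pi_x,\qquad \partial_xg(R):=g(R\cup\{x\})-g(R\setminus\{x\}).
\]
If $h(R)$ does not depend on whether $x\in R$, then conditioning on $R\setminus\{x\}$ gives
\begin{equation}\label{eq:parts}
\E[gh\xi_x]=\pi_x(1-\pi_x)\,\E[h\,\partial_xg].
\end{equation}
Since $\E g$ is multilinear in the $\pi_x$, we also have the Margulis--Russo formula
\begin{equation}\label{eq:russo}
\frac{\partial}{\partial p}\E g=\sum_{x\in V}\E\,\partial_xg,\qquad \frac{\partial}{\partial r}\E g=\sum_{x\in C}\E\,\partial_xg.
\end{equation}

The next two inequalities are standard; see~\cite[Chapter 2]{JLR}.

\begin{lemma}[Chernoff's inequality]\label{lem:chernoff}
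If $Z$ is a sum of independent random variables with values in $[0,1]$ and $t>0$, then $\Prob(|Z-\E Z|\ge t)\le2\exp(-t^2/(2\E Z+t))$.
\end{lemma}

\begin{lemma}[Janson's inequality]\label{lem:janson}
Let $T_1,\dots,T_N$ be nonempty subsets of $X$ and let $\mu:=\sum_i\Prob(T_i\subseteq R)$. Let $\nu$ be the sum of $\Prob(T_i\cup T_j\subseteq R)$ over all ordered pairs $(i,j)$ with $T_i\cap T_j\ne\emptyset$, including those with $i=j$. Then $R$ contains none of the $T_i$ with probability at most $\exp(-\mu^2/(2\nu))$.
\end{lemma}

As degrees may be arbitrarily large, we also need a Bernstein-type bound that is proportional to the variance.

\begin{lemma}\label{lem:tail}
Let $B,\tau>0$ and $L\ge1$. Let $S$ be a sum of independent mean-zero random variables, each at most $B$ in absolute value, with $\Var S\le\tau^2$. If $t\ge2(\tau\sqrt L+BL)$, then $\E(S-t)_+\le2e^{-L}\Var(S)/B$.
\end{lemma}

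\begin{proof}
Put $\lambda:=L/(\tau\sqrt L+BL)$, so that $\lambda B\le1$, $\lambda^2\tau^2\le L$ and $\lambda t\ge2L$. Since $e^y\le1+y+y^2$ for $|y|\le1$, we have $\E e^{\lambda S}\le e^{\lambda^2\Var S}$. Also $(y-2L)_+\le2e^{-2L}(e^y-1-y)$ for all real $y$, because $e^y\ge2(1+y)$ for $y\ge2$. Hence
\[
\lambda\,\E(S-t)_+\le2e^{-2L}\big(e^{\lambda^2\Var S}-1\big)\le2e^{-L}\lambda^2\Var S,
\]
and it remains to use $\lambda\le1/B$.
\end{proof}

\section{Rainbow paths in random subsets}\label{sec:ineq}

Throughout Sections~\ref{sec:ineq}--\ref{sec:exact}, $G$ is a properly edge-coloured Eulerian digraph, $\ell$ is the length of its longest rainbow path, and $R$ is $(p,r)$-random with $p,r\in(0,1)$.

\subsection{The basic inequality}

Let $f_v(R)$ be the greatest length of a rainbow path that starts at $v$ and has all its other vertices and all its colours in $R$. For an edge $e=(v,u)$, put
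\[
e^+:=\{u,c(e)\},\qquad e^-:=\{v,c(e)\},\qquad D_e(R):=f_v(R\cup e^+)-f_u(R\setminus e^-).
\]
By properness, the pairs $e^+$ for the edges leaving a given vertex are disjoint, as are the pairs $e^-$ for the edges entering it. The functions $f_v$ have the following properties.
\begin{enumerate}
\item[\textbf{F1}] $f_v$ is increasing, takes values in $[0,\ell]$, and does not depend on whether $v\in R$.
\item[\textbf{F2}] $D_e(R)\ge1$ for all $e$ and $R$.
\end{enumerate}
For \textbf{F2}, note that a path counted by $f_u(R\setminus e^-)$ avoids $v$ and $c(e)$, so we may put $e$ in front of it.

The \emph{influence} of $x\in X$ at $v$ is $I_v(x):=\E\,\partial_xf_v\ge0$. We write
\[
J_v^V:=\sum_{x\in V}I_v(x),\quad J_v^C:=\sum_{x\in C}I_v(x),\quad J^V:=\sum_vJ_v^V,\quad J^C:=\sum_vJ_v^C,\quad \Lambda^\pm:=\sum_v\sum_{x\in N^\pm(v)}I_v(x),
\]
so that $\Lambda^\pm\le J^V$. We also define
\[
\Delta:=\sum_e(\E D_e-1)\ge0,\qquad Q^+:=\frac1{pr}\sum_{e=(v,x)}\E[f_v\xi_x\xi_{c(e)}],\qquad Q^-:=-\frac1{\bar p\bar r}\sum_{e=(x,v)}\E[f_v\xi_x\xi_{c(e)}].
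\]

\begin{lemma}\label{lem:basic}
We have $m+\Delta\le\bar p\Lambda^++p\Lambda^-+J^C+Q^++Q^-$.
\end{lemma}

\begin{proof}
Let $e=(v,u)$ have colour $c$. By~\eqref{eq:parts},
\begin{align*}
\E f_v(R\cup e^+)&=\E\Big[f_v\Big(1+\frac{\xi_u}p\Big)\Big(1+\frac{\xi_c}r\Big)\Big]=\E f_v+\bar pI_v(u)+\bar rI_v(c)+\frac{\E[f_v\xi_u\xi_c]}{pr},\\
\E f_u(R\setminus e^-)&=\E\Big[f_u\Big(1-\frac{\xi_v}{\bar p}\Big)\Big(1-\frac{\xi_c}{\bar r}\Big)\Big]=\E f_u-pI_u(v)-rI_u(c)+\frac{\E[f_u\xi_v\xi_c]}{\bar p\bar r}.
\end{align*}
Subtract and sum over all edges. The terms $\E f_v$ cancel because $G$ is Eulerian. By properness, each colour influence $I_v(c)$ receives a total coefficient of at most $\bar r+r=1$.
\end{proof}

The following symmetry halves our work.

\begin{obs}\label{obs:reverse}
Reverse all edges of $G$, replace $f_v$ by the function $R'\mapsto\ell-f_v(X\setminus R')$, and replace $R$ by the $(\bar p,\bar r)$-random set $X\setminus R$. Then \textbf{F1} and \textbf{F2} still hold, and $\Delta$ and all influences are unchanged. The quantities $\Lambda^+$ and $\Lambda^-$ are exchanged, as are $Q^+$ and $Q^-$.
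\end{obs}

\begin{proof}
Reversal exchanges $e^+$ and $e^-$, so the random variables $D_e$ and $\partial_xf_v$ are unchanged. Each $\xi_x$ changes sign, and $\E[\ell\,\xi_x\xi_c]=0$ for every vertex $x$ and colour $c$.
\end{proof}

\subsection{Bounding the quadratic terms}

The term of $Q^+$ at $v$ is the correlation of $f_v$ with a sum over the edges leaving $v$. We will replace $f_v$ in this correlation by an average of $f_u$ over out-neighbours $u$ of $v$, at a cost that \textbf{F2} lets us charge to $\Delta$. A fixed $u$ then receives contributions from many different $v$, and these are small in total.

Suppose that all degrees are at least $\delta\ge2$, and set
\[
\kappa:=\Big(\frac{10^5\log\delta}{\delta}\Big)^{1/2},\qquad w_u:=1+\sum_{v\in N^-(u)}\frac1{\deg(v)}+\sum_{v\in N^+(u)}\frac1{\deg(v)}.
\]
Then $\sum_uw_u=3n$, and $w_u=3$ for every $u$ if $G$ is regular.

\begin{lemma}\label{lem:quadratic}
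If $pr\ge\kappa^2$ and $\bar p\bar r\ge\kappa^2$, then
\[
Q^++Q^-\le\frac\Delta2+\kappa\sum_u\sqrt{\frac{w_u}{r\bar r}}\,J_u^V+\frac{2n\ell}{\delta^2}.
\]
\end{lemma}

\begin{proof}
We use only \textbf{F1} and \textbf{F2}, so by Observation~\ref{obs:reverse} it suffices to bound $Q^+$ by half the right-hand side. The hypothesis gives $\kappa<1$, hence $\delta>10^4$. It also gives $r\bar r\ge\kappa^2/2$ and
\[
\mu_v:=pr\deg(v)\ge10^5\log\deg(v)\qquad\text{for every }v.
\]

\textit{\textbf{Moving the terms.}} Let $K$ be a uniformly random subset of $C$, independent of $R$. Expectations now include the choice of $K$. Call an edge a \emph{probe} if its colour is in $K$, and a \emph{carrier} otherwise. Let $S_v$ be the sum of $\xi_x\xi_{c(e)}$ over the probes $e=(v,x)$ leaving $v$, so that
\[
Q^+=\frac2{pr}\sum_v\E[f_vS_v].
\]
Let $A_v(R)$ be the number of carriers $e$ leaving $v$ with $e^+\subseteq R$. This is binomial with mean $\mu_v/2$. For an edge $e=(v,u)$, put
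\[
b_e:=\begin{cases}2/A_v(R\cup e^+)&\text{if $e$ is a carrier and }A_v(R\cup e^+)\ge\mu_v/4,\\0&\text{otherwise,}\end{cases}\qquad Z_e:=b_eS_v.
\]
Thus $0\le b_e\le8/\mu_v$. Given $K$, the variable $b_e$ depends only on the heads and colours of the other carriers leaving $v$, and $S_v$ depends only on the heads and colours of the probes leaving $v$. These two sets of coordinates are disjoint, so $\E Z_e=0$. Moreover, $Z_e$ does not depend on whether $u$, $v$ or $c(e)$ lies in $R$.

The sum of $b_e\one[e^+\subseteq R]$ over the edges leaving $v$ is $2\cdot\one[A_v\ge\mu_v/4]$. Therefore
\[
\frac2{pr}\E[f_vS_v]=\sum_{e\text{ leaving }v}\E[f_v(R\cup e^+)Z_e]+\frac2{pr}\E\big[f_vS_v\one[A_v<\mu_v/4]\big].
\]
By Lemma~\ref{lem:chernoff}, the last term is at most $\ell\deg(v)^2\cdot2e^{-\mu_v/20}\le\ell\delta^{-8}$. The definition of $D_e$ now gives
\begin{equation}\label{eq:split}
Q^+\le\sum_e\E[D_eZ_e]+\sum_{e=(v,u)}\E[f_u(R\setminus e^-)Z_e]+n\ell\delta^{-8}.
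\end{equation}

\textit{\textbf{The first sum.}} Given $K$, the variable $S_v$ is a sum of independent mean-zero terms bounded by $1$, and its variance is at most $\mu_v$. Apply Lemma~\ref{lem:tail} with $B=1$, $\tau^2=\mu_v$, $L=\mu_v/10^4$ and $t=\mu_v/32$. For $e$ leaving $v$, it gives
\[
\E(Z_e-1/4)_+\le\frac8{\mu_v}\E(S_v-\mu_v/32)_+\le16\deg(v)^{-10}.
\]
Since $\E Z_e=0$ and $0\le D_e-1\le\ell$, it follows that
\begin{equation}\label{eq:first}
\sum_e\E[D_eZ_e]=\sum_e\E[(D_e-1)Z_e]\le\frac\Delta4+16n\ell\delta^{-9}.
\end{equation}

\textit{\textbf{The second sum.}} Fix $K$, a carrier $e=(v,u)$, and a probe $(v,x)$ of colour $c'$. The product $b_e\xi_{c'}$ does not depend on the coordinates in $e^-\cup\{x\}$, and $x\notin e^-$. So~\eqref{eq:parts} gives
\[
\E[f_u(R\setminus e^-)b_e\xi_x\xi_{c'}]=p\bar p\,\E[(\partial_xf_u)(R\setminus e^-)\,b_e\xi_{c'}]=\E[\partial_xf_u(R)\,\beta_e\xi_{c'}],
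\]
where
\[
\beta_e:=\frac p{\bar r}\,b_e\one[e^-\cap R=\emptyset]\quad\text{satisfies}\quad0\le\beta_e\le\frac8{r\bar r\deg(v)}.
\]
Hence the second sum in~\eqref{eq:split} equals $\sum_{u,x\in V}\E[\Theta_{u,x}\,\partial_xf_u]$, where
\[
\Theta_{u,x}:=\sum_{\substack{v:\ (v,u)\text{ is a carrier},\\(v,x)\text{ is a probe}}}\beta_{(v,u)}\,\xi_{c(v,x)}.
\]

Condition on $K$ and $R\setminus K$. This determines every $\beta_e$. The colours $c(v,x)$ occurring in $\Theta_{u,x}$ lie in $K$, and they are distinct because the colouring is proper at $x$. So $\Theta_{u,x}$ is now a sum of independent mean-zero terms bounded by $B:=8/(r\bar r\delta)$, and its conditional variance satisfies
\[
\Var\Theta_{u,x}\le\sum_{v\in N^-(u)\cap N^-(x)}\frac{64}{r\bar r\deg(v)^2}\le\frac{64w_u}{r\bar r\delta}=:\tau^2,\qquad\sum_x\Var\Theta_{u,x}\le\frac{64w_u}{r\bar r}.
\]
Take $L:=4\log\delta$ and write $\theta:=\kappa/\sqrt{r\bar r}\le\sqrt2$. Then
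\[
2(\tau\sqrt L+BL)\le0.11\,\theta\sqrt{w_u}+0.001\,\theta^2\le\tfrac12\theta\sqrt{w_u}=:t_u,
\]
so Lemma~\ref{lem:tail} gives $\sum_x\E(\Theta_{u,x}-t_u)_+\le16w_u\delta^{-3}$. Removing the conditioning and using $0\le\partial_xf_u\le\ell$, we obtain
\begin{equation}\label{eq:second}
\sum_{u,x\in V}\E[\Theta_{u,x}\,\partial_xf_u]\le\sum_ut_uJ_u^V+48n\ell\delta^{-3}.
\end{equation}
Substituting~\eqref{eq:first} and~\eqref{eq:second} into~\eqref{eq:split} gives $Q^+\le\Delta/4+\sum_ut_uJ_u^V+n\ell\delta^{-2}$, as required.
\end{proof}

\section{Long rainbow paths in Eulerian digraphs}\label{sec:euler}

In this section we take $p=r$ and write $F_v(r):=\E f_v$. By~\eqref{eq:russo}, $F_v'=J_v^V+J_v^C\ge0$, and $\int_0^1F_v'\le\ell$. We begin with a bound that needs only Lemma~\ref{lem:basic}.

\begin{proof}[Proof of Theorem~\ref{thm:euler}(a)]
Let $x$ be a vertex and $c$ a colour. Since $-r\le\xi_c\le\bar r$, equation~\eqref{eq:parts} gives
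\[
-r^2\bar rI_v(x)\le\E[f_v\xi_x\xi_c]\le r\bar r^2I_v(x),
\]
and the same holds with $I_v(c)$ in place of $I_v(x)$. Averaging the two versions and applying Lemma~\ref{lem:basic}, we get
\[
m\le\Big(1+\frac{\bar r^2}{2r}+\frac{r^2}{2\bar r}\Big)\sum_vF_v'=\frac{1-r\bar r}{2r\bar r}\sum_vF_v'.
\]
Hence $n\ell\ge m\int_0^12r\bar r(1+r\bar r)\,dr=2m/5$.
\end{proof}

For the next two proofs we may assume that $\delta$ is large. Lemmas~\ref{lem:basic} and~\ref{lem:quadratic} show that
\begin{equation}\label{eq:diagonal}
m\le\sum_v\Big(1+\kappa\sqrt{\frac{w_v}{r\bar r}}\Big)F_v'(r)+\frac{2n\ell}{\delta^2}\qquad\text{for }\kappa\le r\le1-\kappa.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $\delta=d$, and recall that $w_v=3$. Divide~\eqref{eq:diagonal} by $1+\kappa\sqrt{3/(r\bar r)}$ and integrate over $[\kappa,1-\kappa]$. Since $1/(1+y)\ge1-y$ and $\int_0^1(r\bar r)^{-1/2}\,dr=\pi$, we obtain $d(1-2\kappa-\sqrt3\pi\kappa)\le(1+2d^{-2})\ell$. Thus $\ell\ge d-O(\kappa d)$.
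\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}(b)]
Let $\lambda:=\sqrt{\log\delta}$. By the AM--GM inequality,
\[
1+\kappa\sqrt{\frac{w_v}{r\bar r}}\le(1+\kappa\lambda w_v)\Big(1+\frac\kappa{\lambda r\bar r}\Big).
\]
Divide~\eqref{eq:diagonal} by the last factor and integrate. As $\int_\kappa^{1-\kappa}(r\bar r)^{-1}\,dr\le2\log(1/\kappa)\le\lambda^2$ and $\sum_vw_v=3n$, this gives
\[
m(1-2\kappa-\kappa\lambda)\le n\ell(1+3\kappa\lambda+2\delta^{-2}).
\]
The result follows because $\kappa\lambda=O(\delta^{-1/2}\log\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
We may assume that $d\ge4$. Deleting a vertex of degree less than $d/2$ keeps the average degree at least $d$. So some subgraph has average degree at least $d$ and minimum degree at least $d/2$. Viewed as a digraph it is Eulerian, and Theorem~\ref{thm:euler}(b) applies with $\delta=d/2$.
\end{proof}

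\section{The exact bound in locally sparse digraphs}\label{sec:exact}

In this section $\eta$ is fixed and $G$ is as in Theorem~\ref{thm:exact}, so $\ell\le d$. Asymptotic notation refers to $d\to\infty$, uniformly in $G$, $p$ and $r$. Put
\[
\gamma:=\eta/6,\qquad\rho:=(\log d)^2/d.
\]
We first show that raising the colour density from $\rho$ to $1-\rho$ loses only $o(1)$ edges, even though the vertex density stays within $[\gamma,1-\gamma]$. We then use the spare vertices to lose less than one edge, in expectation, at each end of the path.

\subsection{The middle of the path}

The gain comes from improving the trivial bound $\Lambda^\pm\le J^V$. As before, we move terms from a vertex to its out-neighbours, this time twice.

\begin{lemma}\label{lem:linear}
If $p\in[\gamma,1-\gamma]$ and $r\in[\rho,1-\rho]$, then $\Lambda^\pm\le(1-\eta/2)J^V+o(J^V+\Delta+n)$.
\end{lemma}

\begin{proof}
Again we use only \textbf{F1} and \textbf{F2}. Reversal preserves local sparsity, so by Observation~\ref{obs:reverse} it suffices to treat $\Lambda^+$. For $a\colon V\times V\to[0,1]$, define
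\[
\langle a\rangle:=\sum_{v,x\in V}a(v,x)I_v(x),\qquad(Ma)(u,x):=\frac1d\sum_{v\in N^-(u)}a(v,x).
\]
We claim that if each row $a(v,\cdot)$ has sum at most $d$ and at most $d^2$ nonzero entries, then
\begin{equation}\label{eq:move}
\langle a\rangle\le\langle Ma\rangle+o(J^V+\Delta+n).
\end{equation}

To see this, let $L_v:=\sum_xa(v,x)\xi_x/(p\bar p)$. This has mean zero and absolute value $O(d)$, and by Lemma~\ref{lem:chernoff} it exceeds $d^{2/3}$ with probability $d^{-\omega(1)}$. So for each edge $e=(v,u)$,
\begin{equation}\label{eq:DL}
\E[D_eL_v]=\E[(D_e-1)L_v]\le d^{2/3}(\E D_e-1)+d^{-\omega(1)}.
\end{equation}
On the other hand, $D_e$ does not depend on the coordinates $u$ and $v$. Thus~\eqref{eq:parts} gives
\[
\E[D_eL_v]=\sum_{x\in V\setminus\{u,v\}}a(v,x)\Big(\frac{\E\big[\one[e^+\subseteq R]\,\partial_xf_v\big]}{pr}-\frac{\E\big[\one[e^-\cap R=\emptyset]\,\partial_xf_u\big]}{\bar p\bar r}\Big).
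\]
Both $prd$ and $\bar p\bar rd$ are at least $\gamma(\log d)^2$. Hence Lemma~\ref{lem:chernoff} shows that, for fixed $(v,x)$ and for fixed $(u,x)$ respectively, each of
\[
\sum_{u\in N^+(v)\setminus\{x\}}\frac{\one[(v,u)^+\subseteq R]}{pr}\ge d-o(d),\qquad\sum_{v\in N^-(u)}a(v,x)\frac{\one[(v,u)^-\cap R=\emptyset]}{\bar p\bar r}\le d\,(Ma)(u,x)+o(d)
\]
fails with probability $d^{-\omega(1)}$. Only $O(nd^3)$ such pairs contribute, all the variables involved are polynomially bounded in $d$, and $I_v(v)=0$. Summing over all edges therefore gives
\[
\sum_{e=(v,u)}\E[D_eL_v]\ge d\langle a\rangle-d\langle Ma\rangle-o(d)J^V-o(n).
\]
Together with~\eqref{eq:DL}, this proves~\eqref{eq:move}.

Now take $a(v,x):=\one[x\in N^+(v)]$, so that $\langle a\rangle=\Lambda^+$. Applying~\eqref{eq:move} to both $a$ and $Ma$, we find that
\[
\Lambda^+\le\big\langle\tfrac12(Ma+M^2a)\big\rangle+o(J^V+\Delta+n).
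\]
Fix $u$ and $x$, and write $U:=N^-(x)$ and $W:=N^-(u)$. Then $(Ma)(u,x)=|U\cap W|/d$, while local sparsity gives
\[
(M^2a)(u,x)=\frac{e_G(U,W)}{d^2}\le\frac{e_G(U,U)+d|W\setminus U|}{d^2}\le1-\eta+\frac{|W\setminus U|}d.
\]
So every entry of $\frac12(Ma+M^2a)$ is at most $1-\eta/2$, which proves the lemma.
\end{proof}

\subsection{The ends of the path}

The next lemma does not use local sparsity. It does use that there are exactly $d$ colours, so that the edges of each colour form a permutation of $V$.

\begin{lemma}\label{lem:ends}
If $p\ge\gamma$, $r=\rho$ and $d$ is large, then $\E f_v\ge\rho d-1+\gamma/2$ for every vertex $v$.
\end{lemma}

\begin{proof}
By monotonicity we may take $p=\gamma$. Choose a constant integer $j\ge24/\gamma$ so large that
\begin{equation}\label{eq:j}
\sum_{i>j}i(1-\gamma)^i+je^{-\gamma j/48}\le\gamma/4.
\end{equation}
Let $k:=|R\cap C|$, which has mean $\rho d$, and call $k-f_v(R)$ the \emph{loss}. By Lemma~\ref{lem:chernoff}, we have $j<k\le2(\log d)^2$ with probability $1-o(1/d)$. It therefore suffices to show that, given any such $k$, the expected loss is at most $1-3\gamma/4+o(1)$.

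List $R\cap C$ in a uniformly random order as $c_1,\dots,c_k$. In this proof a \emph{word} is a sequence of distinct letters from $\{1,\dots,k\}$. For a word $w$, let $x(w)$ be the end of the walk from $v$ that follows the corresponding colours. If $w$ and $w'$ have different sets of letters, then
\begin{equation}\label{eq:collision}
\Prob\big(x(w)=x(w')\big)\le\frac1{d-k+1}.
\end{equation}
Indeed, suppose that $i$ occurs in $w$ but not in $w'$, and fix all the listed colours except $c_i$. Then $x(w')$ is fixed, while $x(w)$ is an injective function of $c_i$, since different choices lead to different out-neighbours and all later steps are permutations.

\textit{\textbf{All but $j$ colours.}} Start with the empty word. While the current word $w$ has fewer than $k-j$ letters, test whether $x(wi)\in R$ for every unused letter $i$, and move to $wi$ for the least successful $i$. Stop if there is none.

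We reveal $R\cap V$ during this process, answering each test of a new vertex with the next in a sequence of independent coin flips. The \emph{ideal run} is the run that these coins would produce if every test concerned a new vertex. It is independent of $c_1,\dots,c_k$. Let $\mathcal W$ consist of the empty word, the words tested in the ideal run and, if that run reaches a word $w^*$ with $k-j$ letters, all extensions of $w^*$.

Since $|\mathcal W|=O(k^2)$, inequality~\eqref{eq:collision} shows that, with probability $1-O(k^4/d)$, words in $\mathcal W$ with different sets of letters have different ends. The opposite event contributes $o(1)$ to the expected loss, so assume that it does not occur. The tested words have distinct sets of letters, so the actual run is the ideal one, and it traces a rainbow path. The ideal run stops with $i>j$ unused letters with probability at most $(1-\gamma)^i$, and the loss is then at most $i$.

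\textit{\textbf{The last $j$ colours.}} Suppose that the run reaches $w^*$, and condition on the colours and on all tests made. The ends of the proper extensions of $w^*$ are untested and differ from $v$. For an ordering $\sigma$ of the $j$ unused letters, let $T_\sigma$ be the set of the $j-1$ vertices $x(w^*\sigma_1\dots\sigma_i)$ with $1\le i<j$. Then $|T_\sigma\cap T_{\sigma'}|$ is at most the number $N$ of indices $1\le i<j$ with $\{\sigma_1,\dots,\sigma_i\}=\{\sigma'_1,\dots,\sigma'_i\}$. For independent uniform $\sigma,\sigma'$ and $1\le t<j$,
\[
\Prob(N\ge t)\le\frac1{j!}\sum_{\substack{a_0+\dots+a_t=j\\a_0,\dots,a_t\ge1}}a_0!\cdots a_t!\le\frac{4^t(j-t)!}{j!}\le\Big(\frac{4e}j\Big)^t.
\]
Here the second inequality follows by induction on $t$ from $\sum_{a=1}^sa!\,(s+1-a)!\le4\,s!$, and the third from $j!/(j-t)!\ge(j!)^{t/j}\ge(j/e)^t$. In the notation of Lemma~\ref{lem:janson}, applied to the sets $T_\sigma$, we obtain
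\[
\frac\nu{\mu^2}\le\sum_{t\ge1}\gamma^{-t}\,\Prob(N\ge t)\le\frac{24}{\gamma j}.
\]
Thus no $T_\sigma$ lies in $R$ with probability at most $e^{-\gamma j/48}$, and in that case the loss is at most $j$. Otherwise choose $\sigma$ with $T_\sigma\subseteq R$, having revealed only the vertices in the sets $T_{\sigma'}$. The loss is now at most $1$. The vertex $x(w^*\sigma)$ is still unrevealed, so it lies in $R$ with probability $\gamma$, and then the loss is $0$. By~\eqref{eq:j}, the expected loss is at most $\gamma/4+1-\gamma+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
For $r\in[\rho,1-\rho]$, take $p:=\gamma+(1-2\gamma)r$ and let $F(r):=\frac1n\sum_v\E f_v$. Lemma~\ref{lem:quadratic} applies with $\delta=d$, and $\kappa/\sqrt{r\bar r}=o(1)$. Combining it with Lemmas~\ref{lem:basic} and~\ref{lem:linear} gives
\[
nd+\Delta/2\le(1-\eta/2)J^V+J^C+o(J^V+\Delta+n).
\]
Since $2\gamma<\eta/2$, equation~\eqref{eq:russo} yields $nF'(r)=(1-2\gamma)J^V+J^C\ge n(d-o(1))$. Integrating, and using Lemma~\ref{lem:ends} at $r=\rho$, we get
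\[
F(1-\rho)\ge(1-\rho)d-1+\gamma/2-o(1).
\]

Now fix $r=1-\rho$. The set $X\setminus R$ has colour density $\rho$ and vertex density at least $\gamma$. Let $g_v$ be the greatest length of a rainbow path that ends at $v$ and has all its other vertices and all its colours in $X\setminus R$. Lemma~\ref{lem:ends}, applied to the reverse of $G$, gives $\E g_v\ge\rho d-1+\gamma/2$. Paths attaining $g_v$ and $f_v(R)$ share no colour and no vertex except $v$, so together they form a rainbow path. Therefore
\[
\ell\ge\frac1n\sum_v\E[g_v+f_v]\ge d-2+\gamma-o(1)>d-2.
\]
As $\ell$ is an integer, $\ell\ge d-1$.
\end{proof}

\section{Digraphs of large minimum out-degree}\label{sec:counter}

We now prove Theorem~\ref{thm:counter}. The digraph is built from trees of words, in which some colours are withheld and replaced by edges leading back to ancestors. These edges count towards the out-degree, but a path that enters a tree at its root cannot use them. We alternate two kinds of tree, so that whatever a path gains in its first tree is lost in the next three.

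\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $k:=\lceil d/399\rceil$ and let $\Sigma$ be a set of $399k$ colours. In this proof, words are finite sequences over $\Sigma$, with repetitions allowed.

\textit{\textbf{Blocks.}} A \emph{guard} is a pair $(Y,h)$, where $Y\subseteq\Sigma$ has size $3y$ for some positive integer $y$, and $h$ is an integer with $0\le h\le y/2$. A \emph{block} is specified by a list of guards whose intervals $[h,h+y)$ are disjoint, and a rule declaring some words \emph{terminal}. Its vertices are the words that have no terminal proper prefix and contain at most $2y$ distinct letters of $Y$, for each guard. The empty word is the \emph{root}.

Whenever $w$ and $wc$ are both vertices, there is a \emph{tree edge} of colour $c$ from $w$ to $wc$. If $w$ is not terminal and contains exactly $2y$ distinct letters of $Y$ for some guard $(Y,h)$, then $w$ also sends \emph{back edges} to its prefixes of lengths $h,\dots,h+y-1$. Such a guard denies $w$ at most $y$ tree edges and supplies $y$ back edges. So every non-terminal vertex has out-degree at least $399k$.

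A rainbow path within a block uses at most six back edges belonging to any one guard. Indeed, between two of them, the number of distinct letters of $Y$ in the current word must rise from less than $h+y$ to $2y$. This takes more than $y-h\ge y/2$ tree edges with colours in $Y$, and $|Y|=3y$. If $h=0$, the same argument allows at most three such back edges.

We use the following blocks, for all choices of subsets of $\Sigma$ of the stated sizes.
\begin{itemize}
\item The \emph{short block} $\mathcal S(U,W)$, where $|U|=9k$ and $|W|=129k$, has the single guard $(U,0)$. A word is terminal if it has length $9k$.
\item The \emph{long block} $\mathcal L(U,Y_1,Y_2)$, where $|U|=9k$, $|Y_1|=3k$ and $|Y_2|=120k$, has the guards $(Y_1,0)$, $(Y_2,k)$ and $(\Sigma\setminus U,41k)$. A word is terminal if its last letter lies in $U$ or repeats an earlier letter.
\end{itemize}
Both kinds of block are finite.

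\textit{\textbf{Joining the blocks.}} We assign a successor block to each terminal vertex $w$. If $w$ lies in $\mathcal L(U,Y_1,Y_2)$, it omits at least $130k$ colours. Choose a set $W$ of $129k$ of them, and let the successor be $\mathcal S(U,W)$. If $w$ lies in $\mathcal S(U,W)$, choose sets $Y_1\subseteq U$ and $Y_2\subseteq W$, of sizes $3k$ and $120k$, that contain no letter of $w$. Choose also a set $U'$ of size $9k$ containing every letter of $w$, and let the successor be $\mathcal L(U',Y_1,Y_2)$.

Take $399k$ disjoint copies of every block, and send a \emph{link} from each terminal vertex to the root of each copy of its successor. Give every back edge and every link a new colour of its own. All out-degrees are now at least $399k\ge d$. The colouring is proper, since the tree edges leaving a vertex have distinct colours and at most one tree edge enters it.

\textit{\textbf{Bounding a rainbow path.}} Let $P$ be a rainbow path, and delete its links to obtain consecutive pieces $P_0,\dots,P_t$. These lie alternately in long and short blocks. For $i\ge1$, the piece $P_i$ starts at a root. It cannot use a back edge, as it has already visited every prefix of its current word. So its colours spell a vertex of its block.

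Suppose that $1\le i<t$ and that $P_i$ lies in a short block. Then $P_i$ has $9k$ distinct colours, and these form the set $U'$ of the next block. To reach a terminal vertex there, $P$ would have to repeat a colour. Hence $t=i+1$.

If $P_0$ lies in a long block $\mathcal L(U,Y_1,Y_2)$, then $t\le2$. The piece $P_0$ uses at most one colour of $U$, since such a colour leads to a terminal vertex. The piece $P_1$ omits $3k$ colours of $U$, and $P_2$ omits at least $k$ of those (an absent piece omits every colour). So $P$ omits at least $k-1$ colours of $\Sigma$. It has at most $18$ back edges and two links, so its length is at most $398k+21$.

If $P_0$ lies in a short block, then $t\le3$. The piece $P_0$ has at most three back edges, and hence at most $4\cdot9k$ tree edges. The piece $P_1$ omits $129k$ colours, $P_2$ omits $120k$ of those, and $P_3$ omits at least $40k$ of the latter. So the length of $P$ is at most $(36k+3)+359k+3=395k+6$.

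In both cases $P$ has length at most $398k+21$, which is less than $0.998d$ for large $d$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

\textbf{Almost complete subgraphs.} We have not resolved Problem~\ref{prob:main} in full. For large $d$, Theorem~\ref{thm:exact} reduces it to digraphs in which some $d$ vertices span $(1-o(1))d^2$ edges. For these we prove only the bound of Theorem~\ref{thm:regular}. In a complete digraph, vertices are used up as quickly as colours, so both densities have to approach zero, and our argument stops when $prd$ falls to about $\log d$. The complete case was settled in~\cite{BMMP}, and it would be natural to try to combine those methods with Theorem~\ref{thm:exact}.

\textbf{Vertices of bounded degree.} The averaging in Lemma~\ref{lem:quadratic} is not available at a vertex of bounded degree, and in an Eulerian digraph such vertices cannot simply be deleted.

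\begin{problem}
Does every properly edge-coloured Eulerian digraph of average out-degree $d$ have a rainbow path of length $d-o(d)$?
\end{problem}

\textbf{Minimum out-degree.} We have not optimised the constant in Theorem~\ref{thm:counter}. Together with the greedy bound in~\cite{BFMPY}, it places the answer to the following question between $1/2$ and $0.998$.

\begin{problem}
What is the largest $\alpha$ such that every properly edge-coloured digraph of minimum out-degree $d$ has a rainbow path of length $(\alpha-o(1))d$?
\end{problem}

\end{document}
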